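\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{The scalar curvature of K\"ahler-Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the scalar curvature of a complete nonflat K\"ahler-Ricci
shrinker of any dimension is somewhere at least $2-\sqrt2$. The only shrinker
for which this is optimal is the product of the Feldman-Ilmanen-Knopf surface
with a flat factor. This gives a sharp gap theorem, and a lower bound for the
blow-up rate of the scalar curvature at Type I singularities.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how small the scalar curvature of a nonflat shrinking
K\"ahler-Ricci soliton can be. Shrinkers model the singularities of the Ricci
flow, so the question is how much curvature a singularity requires. Munteanu
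and M.-T. Wang \cite{MW} proved that a shrinker with bounded Ricci curvature
has curvature tensor of polynomial growth. They deduced that a shrinker of real
dimension $m$ with $|Rc|\leq \frac 1{100m^2}$ is Gaussian. One would like to
know whether the scalar curvature alone has such a gap, where the true
threshold lies, and which soliton occurs there.

We answer these three questions for K\"ahler shrinkers. Nothing is assumed
about the Ricci tensor, the full curvature tensor or the entropy. The threshold
is the same in all complex dimensions $n\geq 2$. It is smaller than the value
$1$ taken by the cylinder $\mathbb P^1\times \mathbb C^{n-1}$, and it
characterizes the soliton that models the blow-down of a $(-1)$-curve.

By a K\"ahler-Ricci shrinker we mean a complete connected K\"ahler manifold
$(M,g,J)$, of complex dimension $n$, with a function $f$ satisfying
\begin{equation}\label{soliton}
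Rc+\nabla ^2f=\frac 12g,\qquad R+|\nabla f|^2=f.
\end{equation}
Here $R$ is the Riemannian scalar curvature, and the second equation fixes the
additive constant in $f$. The flat example is the Gaussian soliton
$(\mathbb C^n,\frac 14|z|^2)$. We write $M_{FIK}$ for the shrinker constructed
by Feldman, Ilmanen and Knopf \cite{FIK} on the blow-up of $\mathbb C^2$ at the
origin. Our main result is the following.

\begin{theorem}
Let $(M,g,f)$ be a K\"ahler-Ricci shrinker other than the Gaussian soliton.
Then $f$ has a critical point $q$ with
\begin{equation*}
R(q)\geq 2-\sqrt 2.
\end{equation*}
If $R\leq 2-\sqrt 2$ at all critical points of $f$, then $n\geq 2$ and $M$ is
holomorphically isometric to $M_{FIK}\times \mathbb C^{n-2}$.
\end{theorem}

The first consequence is the optimal gap theorem.

\begin{corollary}
A K\"ahler-Ricci shrinker satisfies $R\leq 2-\sqrt 2$ everywhere if and only if
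it is the Gaussian soliton or $M_{FIK}\times \mathbb C^{n-2}$. It satisfies
$R<2-\sqrt 2$ everywhere only if it is the Gaussian soliton.
\end{corollary}

Yokota \cite{Y} proved a gap theorem in terms of the entropy; see \cite{CZh}
for recent results of this kind. S. Zhang \cite{ZS} obtained a gap for the
scalar curvature, with a constant depending on the dimension, an upper sectional
curvature bound and a lower bound for the weighted volume. The closest result
to ours is due to J. Zhang \cite[Theorem 4.3]{ZJ}. He showed that a non-Gaussian
K\"ahler-Ricci shrinker has $R\geq \varepsilon _n$ on the unit ball around a
minimum point of $f$. His constant depends on $n$ and comes from a compactness
argument. Theorem 1 gives the exact threshold and the extremal soliton, although
our point $q$ need not be a minimum of $f$.

The second consequence concerns the flow $\partial _tg=-2Rc$. Z. Zhang \cite{ZZ}
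proved that the scalar curvature is unbounded at every finite time singularity
of the K\"ahler-Ricci flow on a compact manifold. For Type I singularities we
obtain the following rate.

\begin{corollary}
Let $g(t)$ be a K\"ahler-Ricci flow on a compact manifold, with maximal time
$T<\infty $ and $|Rm|\leq C(T-t)^{-1}$. Then
\begin{equation*}
\liminf_{t\rightarrow T}\,(T-t)\max R(\cdot ,t)\geq 2-\sqrt 2.
\end{equation*}
If equality holds, then $M_{FIK}\times \mathbb C^{n-2}$ is a blow-up limit of
the flow.
\end{corollary}

The soliton $M_{FIK}$ does occur as such a limit, by M\'aximo \cite{Ma}. We make
no claim about Type II singularities, or about shrinkers which are not
K\"ahler. Concerning the latter, note that Angenent and Knopf \cite{AK} have
constructed nonflat shrinkers which approach a Ricci flat cone.

Our proof uses birational geometry. This is made possible by the theorem of Sun
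and J. Zhang \cite{SZ} that K\"ahler-Ricci shrinkers are algebraic. The soliton
equation enters through a weighted form of the semistability inequality of
Fujita \cite{Fu} and C. Li \cite{Li}. This is known for compact solitons
\cite{HL}, and stability of asymptotically conical shrinkers is treated in
\cite{CE}. We include a proof which needs no curvature bound, following the
convexity method of Berndtsson \cite{Be} and Berman \cite{Bm}. Semistability
was combined with Mori theory by C. Li and Miao \cite{LM} for a different
problem, the volume gap for Fano manifolds.

\section{Proof of the scalar curvature estimate}

Here is an outline of the argument.

At a critical point we have $R=f$, and this number is the weight with which the
soliton vector field acts on the anticanonical bundle $L$. So if $R$ is small at
the critical points, a multiple of $L$ is generated by sections of small weight.
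Multiplication by these sections forces a weighted count of the sections of $kL$
to grow with $k$. On the other hand, the soliton equation says that this count
is stationary. We measure the growth along an extremal contraction of $M$. Every
contraction gives the lower bound $\frac 23$, unless it is generically a blow-up
in codimension two. In the remaining case a finer count gives $2-\sqrt 2$.

We begin with some standard facts. We have $R\geq 0$ by \cite{Ch}. The function
$f$ is proper and grows quadratically, and the volume grows at most
polynomially \cite{CZ}. The vector field $\xi :=2\nabla f$ is complete and real
holomorphic, $J\xi $ is Killing, and $0\leq \xi f\leq 2f$. Set
\begin{equation*}
d\mu :=(4\pi )^{-n}dv,\qquad d\nu :=e^{-f}d\mu ,\qquad
I(\kappa ):=\kappa ^n\int_Me^{-\kappa f}d\mu .
\end{equation*}
By (\ref{soliton}), the operator $\Delta _f=\Delta -\nabla f\cdot \nabla $
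satisfies $\Delta _ff=n-f$. Therefore
\begin{equation}\label{stationary}
\mathcal L_\xi \nu =2(n-f)\nu \qquad \text{and}\qquad I'(1)=0.
\end{equation}

We use the theorem of Sun and Zhang \cite{SZ} in the following form.

\smallskip
\emph{The manifold $M$ is a quasi-projective variety. There is a projective
morphism $\pi :M\rightarrow Y$ onto a normal affine variety, with
$\pi _*\mathcal O_M=\mathcal O_Y$, such that $L:=-K_M$ is $\pi $-ample. The flows
of $\xi $ and $J\xi $ lie in an algebraic torus $\mathbb T$ acting on $M$ and
$Y$, and every nonconstant eigenfunction of $\xi $ in $\mathcal O(Y)$ has
positive eigenvalue.}
\smallskip

Thus the backward flow of $\xi $ contracts $Y$ to a point $o$, and the critical
points of $f$ lie in the compact fiber $\pi ^{-1}(o)$. Every backward trajectory
in $M$ accumulates at a critical point, since $f$ is proper. The number we have
to estimate is
\begin{equation*}
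\sigma :=\max_{\{\nabla f=0\}}R=\max_{\{\nabla f=0\}}f.
\end{equation*}

Let $H_k$ be the space of algebraic sections of $kL$. We call a nonzero rational
section $s$ of $kL$ \emph{homogeneous of weight} $w=w(s)$ if
$\mathcal L_\xi s=(w-nk)s$. Weights add under multiplication. Each $H_k$ is a
finite module over $H_0=\mathcal O(Y)$, and is the direct sum of finite
dimensional weight spaces. We write $H_k^{\leq u}$ for the sum of those of
weight at most $u$.

In holomorphic coordinates, let $e^{-\phi }$ be the density of $\nu $. This is a
Hermitian metric on $L$, and (\ref{soliton}) says that its curvature
$i\partial \bar \partial \phi $ is half the K\"ahler form. For homogeneous
$s\in H_k$, formula (\ref{stationary}) gives
\begin{equation}\label{transport}
\xi |s|^2=2(w-kf)|s|^2,\qquad
\mathcal L_\xi \left( |s|^2\nu \right) =2\left( w+n-(k+1)f\right) |s|^2\nu .
\end{equation}
The first identity shows that $w\geq 0$, because $|s|$ is bounded along backward
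trajectories. It also shows that
\begin{equation}\label{weight}
w(s)=kf(q)\quad \text{if }\nabla f(q)=0\text{ and }s(q)\neq 0.
\end{equation}
By the second identity, each measure $f^a|s|^2\nu $ decays exponentially along
the flow out of a large level set of $f$, so it has finite mass. Suppose that
$\int_M|s|^2d\nu =1$ and let $b=\frac{w+n}{k+1}$. Integrating the second identity
against $1$ and against $f-b$, we get
\begin{equation}\label{concentration}
\int_Mf|s|^2d\nu =b,\qquad
\int_M(f-b)^2|s|^2d\nu =\frac 1{k+1}\int_M|\nabla f|^2|s|^2d\nu \leq \frac b{k+1}.
\end{equation}

A nonconstant homogeneous function $z\in H_0$ lies in $L^2(\nu )$ and satisfies
$\Delta _fz=-\frac 12w(z)z$. The first nonzero eigenvalue of $-\Delta _f$ is at
least $\frac 12$, and eigenfunctions with eigenvalue $\frac 12$ have vanishing
Hessian \cite{ChZ}. Hence
\begin{equation}\label{lich}
w(z)\geq 1,\qquad \text{and}\quad \nabla ^2z=0\ \text{ if }w(z)=1.
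\end{equation}

Throughout, $N$ is a fixed, sufficiently divisible integer and $k$ runs over its
multiples. In particular $NL$ is globally generated, and $H_N$ generates
$\bigoplus_kH_k$ over $H_0$. Fix homogeneous generators $z_a$ of the algebra
$H_0$, of positive weight. Choose finitely many homogeneous $x_i\in H_N$, each
nonzero at some critical point, with no common zero on the critical set. Their
common zero set is closed and invariant under the flow, hence empty. By
(\ref{weight}),
\begin{equation}\label{generators}
\text{the sections }x_i\text{ generate }NL\text{, and }w(x_i)\leq N\sigma .
\end{equation}

An \emph{invariant valuation} is the order of vanishing $v$ along a
$\mathbb T$-invariant prime divisor $D$ on a smooth equivariant birational model
$\widetilde M\rightarrow M$. Its log discrepancy is
$A(v)=1+v(K_{\widetilde M/M})$.

A section in $H_k$ of weight $w$ is a polynomial of degree $k/N$ in fixed
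generators of $H_N$, and of degree at most $Cw$ in the $z_a$. After division by
$x_1^{k/N}$, it is a rational function whose poles are bounded by $C(k+w)$ times
a fixed ample divisor on a projective compactification of $\widetilde M$.
Consequently
\begin{equation}\label{rough}
\dim H_k^{\leq u}\leq C(k+u)^n,\qquad v(s)\leq C_v\left( k+w(s)\right) .
\end{equation}

Sections of different weights are orthogonal in $L^2(\nu )$. Let $s_1,s_2,\dots $
be an orthonormal basis of $H_k$ consisting of homogeneous sections, with
weights $w_j$. If an invariant valuation $v$ is given, we choose the basis so
that each subspace $\{v\geq \lambda \}$ is spanned by some of the $s_j$, and we
put $\lambda _j=v(s_j)$. The weighted count mentioned above is
\begin{equation*}
Z_k(t):=\sum_je^{-tw_j}.
\end{equation*}

The first two Lemmas adapt known facts about compact manifolds.

\begin{lemma}
If $t\rightarrow 0$ and $kt\rightarrow \kappa \in (0,\infty )$, then
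$t^nZ_k(t)\rightarrow I(\kappa )$.
\end{lemma}

Proof. A holomorphic $L^2$ section of $kL$ is the sum of its Fourier components
under the compact torus generated by $J\xi $. Each component is algebraic.
Indeed, by relative GAGA it defines a homogeneous element of the completion of
$H_k$ at $o$, and this completion is the product of the weight spaces. So
$B_k:=\sum_j|s_j|^2$ is the Bergman function of $kL$ for the measure $\nu $, and
\begin{equation}\label{bergman}
k^{-n}B_k\rightarrow e^f\quad \text{uniformly on compact sets.}
\end{equation}
This is the usual peak section estimate \cite{T}. The upper bound is the local
mean value inequality. The lower bound uses only the $L^2$ estimate for
$\bar \partial $ on $K_M+(k+1)L$, which holds on a complete K\"ahler manifold
without curvature assumptions \cite[Th\'eor\`eme 4.1]{D}.

Let $\chi $ be a continuous function on $\mathbb R$ with compact support. We
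follow the support of $\chi (f)$ along $\xi $ for unit time. Then
(\ref{transport}) shows that its mass for the measure $|s_j|^2\nu $ is at most
$e^{Ck-2w_j}$. By (\ref{rough}), the terms with $w_j\geq Ck$ contribute $o(1)$
to $\int \chi (f)B_kd\nu $. There are $O(k^n)$ other terms. By
(\ref{concentration}), each of them contributes $\chi (w_j/k)+o(1)$, uniformly
in $j$. So (\ref{bergman}) gives
\begin{equation*}
k^{-n}\sum_j\chi (w_j/k)\rightarrow \int_M\chi (f)d\mu .
\end{equation*}
By (\ref{rough}) this extends to $\chi (x)=e^{-\kappa x}$, locally uniformly in
$\kappa >0$. $\blacksquare $

\begin{lemma}
For every invariant valuation $v$,
\begin{equation*}
\limsup_{k\rightarrow \infty }\,k^{-n-1}\sum_j\lambda _je^{-w_j/k}\leq A(v)I(1).
\end{equation*}
\end{lemma}

Proof. By (\ref{rough}), it suffices to treat the finite sum over $w_j\leq bk$,
for any fixed $b$. All sums in this proof are over that range. For
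$\tau \in \mathbb R$ put
\begin{equation*}
Q_\tau :=1+\sum_je^{\tau \lambda _j}|s_j|^2,\qquad
\Psi (\tau ):=-\log \int_MQ_\tau ^{-1/k}d\nu .
\end{equation*}
We claim that $\Psi $ is convex. If $s_j$ is given locally by the holomorphic
function $\hat s_j$, then $Q_\tau ^{-1/k}\nu $ has density $e^{-\phi _\tau }$,
where
\begin{equation*}
\phi _\tau =\frac 1k\log \Big( e^{k\phi }+\sum_je^{\tau \lambda _j}|\hat s_j|^2\Big) .
\end{equation*}
This function is strictly plurisubharmonic in the space variables. It is jointly
plurisubharmonic when $\tau $ is regarded as the real part of a complex variable.
Hence $\ddot \phi _\tau \geq |\bar \partial \dot \phi _\tau |^2$, with the norm
taken in the metric $i\partial \bar \partial \phi _\tau $.

The functions $\dot \phi _\tau $ and $\ddot \phi _\tau $ are globally defined and
bounded. Let $h$ be the orthogonal projection of $\dot \phi _\tau $ onto the
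holomorphic functions in $L^2(e^{-\phi _\tau })$. Since $M$ carries a complete
K\"ahler metric, the $L^2$ estimate \cite[Th\'eor\`eme 4.1]{D} on
$K_M+L=\mathcal O_M$ gives
\begin{equation*}
\int_M|\dot \phi _\tau -h|^2e^{-\phi _\tau }\leq
\int_M|\bar \partial \dot \phi _\tau |^2e^{-\phi _\tau }\leq
\int_M\ddot \phi _\tau e^{-\phi _\tau }.
\end{equation*}
All the data are invariant under $J\xi $, so $h$ is invariant too. As $h$ is
holomorphic, $\xi h=0$. Thus $|h|$ attains its maximum on the critical set, and
$h$ is constant. The inequality now says that, for the probability measure
proportional to $e^{-\phi _\tau }$, the variance of $\dot \phi _\tau $ is at most
the mean of $\ddot \phi _\tau $. This is the statement $\Psi ''\geq 0$.

Take a small coordinate polydisc at a general point of $D$, with
$D=\{\zeta _1=0\}$. There $|s_j|^2\leq C|\zeta _1|^{2\lambda _j}$, and the
pull-back of $\nu $ has density comparable to $|\zeta _1|^{2A(v)-2}$. On the set
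$|\zeta _1|^2\leq e^{-\tau }$ the function $Q_\tau $ is bounded independently of
$\tau $. This set has measure at least $ce^{-A(v)\tau }$ for large $\tau $. So
$\Psi (\tau )\leq A(v)\tau +C$, and convexity gives $\Psi '(0)\leq A(v)$. That
is,
\begin{equation*}
\frac 1k\sum_j\lambda _j\int_M|s_j|^2Q_0^{-1-1/k}d\nu \leq
A(v)\int_MQ_0^{-1/k}d\nu \leq A(v)I(1).
\end{equation*}
By (\ref{bergman}) we have $Q_0^{-1-1/k}\geq (1-o(1))k^{-n}e^{-f}$ on
$\{f\leq b+1\}$. By (\ref{concentration}), the $j$-th integral on the left is
then at least $(1-o(1))k^{-n}e^{-w_j/k}$, uniformly in $j$. $\blacksquare $

We now turn to lower bounds for $\sigma $. The first one disposes of the case
where $\pi $ is not birational.

\begin{lemma}
We have $\sigma \geq n-\dim Y$.
\end{lemma}

Proof. The $z_a$ and $x_i$ define a proper map from the total space of $-NL$ to
an affine space. Hence $\bigoplus_kH_k$ is a finite graded module over the
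polynomial ring in these variables. Such a module has the same graded dimensions
as a finite direct sum of shifted polynomial rings, each in a subset of the
variables. To see this, pass to an initial module and filter it by quotients by
monomial prime ideals.

Consider a summand involving $\alpha $ of the $z_a$ and $\beta $ of the $x_i$.
Since each $H_k$ is a finite $\mathcal O(Y)$-module, $\alpha \leq \dim Y$. If
$\beta =0$, the summand does not contribute for large $k$. If $\beta \geq 1$,
its contribution to $Z_k(t)$ is a Riemann sum. As $t\rightarrow 0$ and
$kt\rightarrow \kappa $, it is asymptotic to a positive constant times
\begin{equation}\label{simplex}
t^{1-\alpha -\beta }\,\kappa ^{\beta -1}\int_\Sigma
\exp \Big( -\frac \kappa N\sum_ip_iw(x_i)\Big) dp.
\end{equation}
Here $\Sigma =\{p_i\geq 0,\ \sum p_i=1\}$ is the simplex on the $\beta $
variables. By Lemma 1 we have $\alpha +\beta \leq n+1$, and only the summands
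with $\alpha +\beta =n+1$ contribute to $I$. For these,
$\beta -1\geq n-\dim Y$. So (\ref{generators}) and (\ref{simplex}) show that
\begin{equation*}
e^{\sigma \kappa }I(\kappa )=\sum_{r\geq n-\dim Y}a_r\kappa ^r,\qquad a_r\geq 0.
\end{equation*}
Take the logarithmic derivative at $\kappa =1$ and use $I'(1)=0$.
$\blacksquare $

For the next Lemma we recall some Mori theory, see \cite[Chapter 3]{KM}. Since
$-K_M$ is $\pi $-ample, the cone of curves of $M$ over $Y$ is spanned by finitely
many extremal rays. Every $\pi $-nef line bundle has a globally generated
multiple, as $Y$ is affine. Each ray has a $\mathbb T$-equivariant contraction,
which is divisorial or small if $\pi $ is birational. In the divisorial case the
exceptional locus is a prime divisor, and we let $M^+$ be the target. In the
small case we let $M^+$ be the flip, which exists by \cite{BCHM}. In both cases
$M^+$ is $\mathbb Q$-factorial and terminal. In particular it is Cohen-Macaulay
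and smooth in codimension two \cite[5.18, 5.22]{KM}.

\begin{lemma}
Suppose that $\sigma <\frac 23$. Then $\pi $ is birational, and every extremal
ray is spanned by the members $C$ of a family of curves which covers a prime
divisor $E$ and satisfies $K_M\cdot C=E\cdot C=-1$. The divisor $E$ is
$\mathbb T$-invariant.
\end{lemma}

Proof. By Lemma 3, $\pi $ is birational. Fix an extremal ray. Take a smooth
$\widetilde M$ with equivariant projective birational morphisms $p$ to $M$ and
$p^+$ to $M^+$, such that the exceptional locus of $p^+$ is a simple normal
crossing divisor. Write
\begin{equation*}
p^*K_M=(p^+)^*K_{M^+}+F.
\end{equation*}
The $\mathbb Q$-divisor $F$ is effective, nonzero and $p^+$-exceptional. Since
$-F$ is $p^+$-nef, its support is a union of fibers of $p^+$, see
\cite[3.38, 3.39]{KM}. For a divisorial valuation $v$, the log discrepancy over
$M^+$ is $A^+(v)=A(v)+v(F)$. Let $W$ be an irreducible component of $p^+(F)$,
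with generic point $\eta $ and codimension $d\geq 2$. We will prove that
\begin{equation}\label{codim}
\sigma \geq \frac{d-1}d.
\end{equation}

\emph{Step 1.} We claim that there is an invariant valuation $v$, with center
$W$ on $M^+$, such that $\delta :=v(F)$ is positive and
\begin{equation}\label{threshold}
1+\frac{A(v)}\delta \leq d.
\end{equation}
We use the Hilbert polynomial argument which bounds the index of a Fano
manifold. Let $U$ be the index one cover of a neighborhood of $\eta $
\cite[5.19]{KM}, localized at a point over $\eta $. Let $\rho :U'\rightarrow U$
be a resolution which maps to $\widetilde M$. Both $K_M$ and $K_U$ are Cartier,
so the pull-back $F'$ of $F$ is an integral divisor. It lies over the closed
point of $U$, and $-F'$ is $\rho $-nef. For $j\geq 0$ consider the ideals
\begin{equation*}
\mathcal J_j:=\rho _*\mathcal O(K_{U'/U}-jF').
\end{equation*}
The higher direct images vanish by the relative Kawamata-Viehweg theorem. So the
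length of $\mathcal J_j/\mathcal J_{j+1}$ is the Euler characteristic of
$K_{U'/U}-jF'$ on $F'$. This is a polynomial in $j$ of degree at most $d-1$. It
is not identically zero, because $\bigcap_j\mathcal J_j=0$. Therefore it cannot
vanish at all of $0,\dots ,d-1$, and $\mathcal J_d\neq \mathcal O_U$.

Thus $K_{U'/U}-dF'$ is not effective. In other words, some prime divisor on $U'$
has log discrepancy over $U$ at most $d$ times its coefficient in $F'$. Under a
finite cover which is \'etale in codimension one, both numbers are multiplied by
the ramification index \cite[proof of 5.20]{KM}. So the pair
$(\widetilde M,dF-K_{\widetilde M/M^+})$ is not klt over any neighborhood of
$\eta $. Its boundary has simple normal crossings. Hence one of its components,
whose image contains $\eta $, has coefficient at least $1$. This component is
$\mathbb T$-invariant, and its valuation satisfies $0<A^+(v)\leq d\,v(F)$. Its
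center lies in $p^+(F)$ and so equals $W$. This proves (\ref{threshold}).

\emph{Step 2.} Next we show that for all $u$,
\begin{equation}\label{growth}
\dim H_{k+N}^{\leq u+N\sigma }\geq \sum_{w_j\leq u}
\left( 1+\frac{(d-1)N}{k+N+\lambda _j/\delta }\right) .
\end{equation}
Sections of $-kK_M$ push forward to sections of $-kK_{M^+}$. We trivialize
$-NK_{M^+}$ at $\eta $ and regard all $H_k$ as subspaces of the local ring
$\mathcal O=\mathcal O_{M^+,\eta }$. The value of $v$ on the element of
$\mathcal O$ defined by $s\in H_k$ is $v(s)+k\delta $.

By (\ref{generators}), the common zero set of the $x_i$ on $M^+$ is $p^+(F)$. So
$d$ general linear combinations $\theta _1,\dots ,\theta _d$ of the $x_i$ form a
system of parameters of $\mathcal O$. They belong to $H_N^{\leq N\sigma }$. Let
$\mathfrak q$ be the ideal they generate. Since $\mathcal O$ is Cohen-Macaulay,
they form a regular sequence, and
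\begin{equation*}
\bigoplus_a\mathfrak q^a/\mathfrak q^{a+1}
=(\mathcal O/\mathfrak q)[X_1,\dots ,X_d].
\end{equation*}

Let $S$ be a finite dimensional complex subspace of the degree $a$ part of this
ring. We have the following form of the local LYM inequality:
\begin{equation}\label{shadow}
\dim (X_1S+\dots +X_dS)\geq \left( 1+\frac{d-1}{a+1}\right) \dim S.
\end{equation}
To check it, choose a basis for the complex span of the coefficients occurring
in $S$ and pass to leading terms. This reduces us to a set of monomials of
degree $a$. Let each monomial $X^m$ in the set send the amount $m_i+1$ to
$X_iX^m$. It sends $a+d$ in total, and a monomial of degree $a+1$ receives at
most $a+1$. This gives (\ref{shadow}).

We apply (\ref{shadow}) to the spaces of initial forms of $H_k^{\leq u}$. Let
$a_1,a_2,\dots $ be the degrees of a basis of these initial forms. Since
$\theta _iH_k^{\leq u}\subset H_{k+N}^{\leq u+N\sigma }$, we get
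\begin{equation*}
\dim H_{k+N}^{\leq u+N\sigma }\geq \sum_j\left( 1+\frac{d-1}{a_j+1}\right) .
\end{equation*}
If $s\in \mathfrak q^a$, then $v(s)+k\delta \geq aN\delta $. So for every $a$,
the number of $a_j\geq a$ is at most the number of $j$ with $w_j\leq u$ and
$k+\lambda _j/\delta \geq aN$. After reordering the $a_j$ we therefore have
$Na_j\leq k+\lambda _j/\delta $. This proves (\ref{growth}).

\emph{Step 3.} Integrate (\ref{growth}) against $te^{-tu}du$ over $\mathbb R$ and
use Jensen's inequality. The result is
\begin{equation}\label{step}
e^{tN\sigma }\frac{Z_{k+N}(t)}{Z_k(t)}\geq
1+\frac{(d-1)N}{k+N+\bar \lambda /\delta },\qquad
\bar \lambda :=\frac 1{Z_k(t)}\sum_j\lambda _je^{-tw_j}.
\end{equation}
Fix a small $\varepsilon >0$. Take $t=1/k_0$ and
$k_0\leq k\leq (1+\varepsilon )k_0$. Then $e^{-tw_j}\leq e^{-w_j/k}$, so Lemmas 1
and 2 give $\bar \lambda \leq (A(v)+O(\varepsilon ))k_0$ for large $k_0$. We
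multiply the inequalities (\ref{step}) over this range of $k$ and let
$k_0\rightarrow \infty $. By Lemma 1,
\begin{equation*}
\varepsilon \sigma +\log \frac{I(1+\varepsilon )}{I(1)}\geq
\frac{\varepsilon (d-1)}{1+A(v)/\delta +O(\varepsilon )}.
\end{equation*}
Divide by $\varepsilon $ and let $\varepsilon \rightarrow 0$. Then $I'(1)=0$ and
(\ref{threshold}) give (\ref{codim}).

\emph{Step 4.} As $\sigma <\frac 23$, we conclude that $d=2$. So $M^+$ is smooth
at $\eta $. The valuation $v_0$ of the ordinary blow-up of $\eta $ has
$A^+(v_0)=2$ and $v_0(F)>0$. Hence $A(v_0)<2$. Since $M$ is smooth, $v_0$ must
be the valuation of a prime divisor $E$ on $M$ itself. Thus the contraction is
divisorial, with exceptional divisor $E$. Because $-E$ is relatively ample, the
contraction agrees with the blow-up of $W$ over a neighborhood of $\eta $. The
general fibers of $E\rightarrow W$ are the required curves. $\blacksquare $

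The constant $2-\sqrt 2$ comes from the last Lemma.

\begin{lemma}
Let $E\subset M$ be a $\mathbb T$-invariant prime divisor with
$\dim \pi (E)\leq n-2$. Suppose that $-E$ and $L+E$ are $\pi $-nef. Then
$\sigma \geq 2-\sqrt 2$. If equality holds, then
\begin{equation}\label{linear}
I(\kappa )=e^{-\sigma \kappa }(a_0+a_1\kappa )\qquad \text{with }a_1>0,
\end{equation}
and $\xi $ acts with weight $\sqrt 2$ on the fiber of $\mathcal O(-E)$ at some
critical point lying on $E$.
\end{lemma}

Proof. We may assume that $-NE$ and $N(L+E)$ are globally generated. As in
(\ref{generators}), choose finitely many homogeneous sections $u_j$ generating
$-NE$, each nonzero at some critical point. They are functions vanishing on $E$,
so their weights are positive. Let $Nc=w(u_1)$ be the largest weight, and let
$q$ be a critical point where $u_1$ generates $-NE$. A function of positive
weight vanishes at $q$, so $q\in E$. The weight of $\mathcal O(-E)$ at $q$ is
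$c$.

Let $\psi $ be a homogeneous section of $N(L+E)$ which is nonzero at $q$. As a
rational section of $NL$, it has a pole of order exactly $N$ along $E$. Applying
(\ref{weight}) to $\psi u_1$, we find
\begin{equation}\label{psi}
w(\psi )=N(f(q)-c)\leq N(\sigma -c).
\end{equation}

For multiples $k,l\geq 0$ of $N$, let $H_{k,l}\subset H_k$ be the space of
sections vanishing to order at least $l$ along $E$. Set
$G_{k,l}=H_{k,l}/H_{k,l+N}$, and let $Z_{k,l}(t)$ be the sum of $e^{-tw}$ over a
homogeneous basis of $G_{k,l}$. Then $Z_k=\sum_lZ_{k,l}$.

The $z_a,x_i,u_j$ define a proper map from the total space of $(-NL)\oplus (NE)$
to an affine space. Hence $\bigoplus H_{k,l}$ and its quotient
$\bigoplus G_{k,l}$ are finite modules over the polynomial ring in these
variables. We decompose the quotient as in Lemma 3. Consider a summand with
$\alpha $ variables $z_a$, $\beta \geq 1$ variables $x_i$ and $\gamma $ variables
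$u_j$. Each $G_{k,l}$ is a finite $\mathcal O(Y)$-module supported on $\pi (E)$,
so
\begin{equation}\label{alpha}
\alpha \leq n-2.
\end{equation}

Let $t\rightarrow 0$ and $kt\rightarrow \kappa >0$. A summand with $\gamma =0$
occurs for a single value of $l$. Multiplication by a fixed power of $u_1$
embeds $H_k$ in $H_{k,l+N}$, so for this $l$ we have
\begin{equation*}
Z_{k,l}(t)\leq (1-e^{-Ct})Z_k(t)=O(t^{1-n}).
\end{equation*}
Such summands therefore do not contribute to $I$.

If $\gamma \geq 1$ and $lt\rightarrow y>0$, the contribution of the summand to
$Z_{k,l}(t)$ is asymptotic to a positive constant times
\begin{equation*}
t^{2-\alpha -\beta -\gamma }\kappa ^{\beta -1}y^{\gamma -1}
\int_\Sigma e^{-\frac \kappa N\sum p_iw(x_i)}dp
\int_{\Sigma '}e^{-\frac yN\sum p_j'w(u_j)}dp',
\end{equation*}
where $\Sigma '$ is the simplex on the $\gamma $ variables. Since $w(u_j)>0$, the
contribution decays exponentially in $lt$, and we may sum over $l$ by dominated
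convergence. Lemma 1 then shows that $\alpha +\beta +\gamma \leq n+1$. If
equality holds, $\beta +\gamma \geq 3$ by (\ref{alpha}). We conclude that
\begin{equation*}
P(\kappa ,y):=\frac 1Ne^{\sigma \kappa +cy}\lim t^{n-1}Z_{k,l}(t)
\end{equation*}
is an everywhere convergent power series with nonnegative coefficients and no
constant term. Moreover $Pe^{-cy}$ is a finite sum of products of a function of
$\kappa $ and an exponentially decaying function of $y$, and
\begin{equation}\label{IP}
I(\kappa )=e^{-\sigma \kappa }\int_0^\infty P(\kappa ,y)e^{-cy}dy.
\end{equation}

Multiplication by $\psi $ embeds $G_{k,l}$ in $G_{k+N,l-N}$ for $l\geq N$. By
(\ref{psi}), the quantity $e^{t(\sigma k+cl)}Z_{k,l}(t)$ does not decrease under
this step. In the limit we obtain
\begin{equation}\label{monotone}
P_\kappa \geq P_y.
\end{equation}

For a function $G(\kappa ,y)$ let us write
\begin{equation*}
\langle G\rangle :=\frac 1{e^\sigma I(1)}\int_0^\infty G(1,y)e^{-cy}dy,
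\qquad \text{and set}\quad p_0:=\frac{P(1,0)}{e^\sigma I(1)}.
\end{equation*}
We use (\ref{IP}), the identity $I'(1)=0$, and Lemma 2 for the order of
vanishing along $E$, which has log discrepancy $1$. They give
\begin{equation*}
\langle P\rangle =1,\qquad \langle P_\kappa \rangle =\sigma ,\qquad
\langle yP\rangle \leq 1.
\end{equation*}
Since $P$ has nonnegative coefficients and no constant term, we have
$\kappa P_\kappa +yP_y\geq P$. Integration by parts yields
\begin{equation}\label{first}
1\leq \langle P_\kappa \rangle +\langle yP_y\rangle
=\sigma +c\langle yP\rangle -1\leq \sigma +c-1.
\end{equation}
For the same reason, $P_\kappa (1,y)\geq P_\kappa (1,0)\geq P(1,0)$, and so
$c\sigma \geq p_0$. On the other hand, (\ref{monotone}) gives
$\sigma \geq \langle P_y\rangle =c-p_0$. Adding these two inequalities, we get
\begin{equation}\label{second}
\sigma \geq \frac c{1+c}.
\end{equation}

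Suppose that $\sigma \leq 2-\sqrt 2$. Then $c\geq \sqrt 2$ by (\ref{first}), and
(\ref{second}) gives
\begin{equation*}
\sigma \geq \frac{\sqrt 2}{1+\sqrt 2}=2-\sqrt 2.
\end{equation*}
Hence $\sigma =2-\sqrt 2$ and $c=\sqrt 2$, and equality holds throughout
(\ref{first}). This forces $P$ to be a linear form. Now (\ref{linear}) follows
from (\ref{IP}), and $a_1>0$ because $I'(1)=0$. $\blacksquare $

We can now prove the inequality in Theorem 1. Let $M$ be a non-Gaussian
shrinker. We may assume that $\sigma <\frac 23$, so that $\pi $ is birational.

First, $\pi $ is not an isomorphism. Otherwise we could choose homogeneous
functions $z_1,\dots ,z_n$ which are coordinates at $o$. The eigenvalues of
$\nabla ^2f$ at $o$ are then the numbers $\frac 12w(z_a)$, each taken twice. Thus
\begin{equation*}
0\leq R(o)=n-\Delta f(o)=n-\sum_aw(z_a).
\end{equation*}
By (\ref{lich}), all the weights equal $1$ and all the $dz_a$ are parallel. So
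$M$ would be the Gaussian soliton.

Hence there is at least one extremal ray. Let $C_j$ and $E_j$ be the curves and
divisors which Lemma 4 attaches to the extremal rays. Different rays may have
the same divisor. Since $\pi $ is birational and $Y$ is affine, there is an
effective divisor $B$ linearly equivalent to $K_M$. Let $b_j$ be the coefficient
of $E_j$ in $B$, and number the rays so that $b_1$ is largest. Put $E=E_1$.

The curves $C_j$ cover $E_j$, so they have nonnegative intersection with every
other prime divisor. If $E_j\neq E$ and $E\cdot C_j\geq 1$, we would get
\begin{equation*}
-1=B\cdot C_j\geq b_1-b_j\geq 0.
\end{equation*}
Therefore $E\cdot C_j\in \{0,-1\}$ for every $j$. As $L\cdot C_j=1$, both $-E$
and $L+E$ are $\pi $-nef. Also $\dim \pi (E)\leq n-2$, because $E$ is covered by
contracted curves. Lemma 5 now gives $\sigma \geq 2-\sqrt 2$. $\blacksquare $

\section{Rigidity and gap theorems}

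It remains to treat the case of equality and to deduce the Corollaries. We need
two classification results. The first goes back to Ando \cite{An}, and we use it
in the form of \cite[Theorem 4.1]{AW}. Consider a projective birational morphism
from a smooth variety onto a normal variety, with relatively ample anticanonical
bundle. Near a one dimensional fiber, it is the blow-up of a smooth variety
along a smooth subvariety of codimension two. The second is the classification
of K\"ahler-Ricci shrinker surfaces \cite{CDS, BCCD, LW}. It shows that $M_{FIK}$
is the only shrinker on the blow-up of $\mathbb C^2$ at a point.

\textit{Proof of the rigidity statement in Theorem 1.}

Let $M$ be non-Gaussian with $\sigma \leq 2-\sqrt 2$. By the previous section,
$\pi $ is birational and equality holds in Lemma 5 for some divisor $E$. So
(\ref{linear}) gives
\begin{equation*}
\int_Me^{-\kappa (f-\sigma )}d\mu =a_0\kappa ^{-n}+a_1\kappa ^{1-n},\qquad a_1>0.
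\end{equation*}
The function $f$ is Morse-Bott, because it is a Hamiltonian for a Killing field.
We let $\kappa \rightarrow \infty $ and apply Laplace's method. It follows that
$\min f=\sigma $, and that the minimum set has complex dimension one. In
particular every critical point is a minimum.

The forward trajectory of a point of the compact fiber $\pi ^{-1}(o)$ accumulates
at a critical point, and $f$ does not decrease along it. Hence $\pi ^{-1}(o)$ is
the minimum set, which is a curve. Thus $Y$ is smooth near $o$, and there $\pi $
is the blow-up of a smooth invariant subvariety of codimension two.

Choose homogeneous functions $z_1,\dots ,z_n$ which are coordinates at $o$, such
that the center is $\{z_1=z_2=0\}$. They generate the positively graded ring
$\mathcal O(Y)$, so $Y=\mathbb C^n$. Since the backward flow contracts $Y$ to $o$,
the manifold $M$ is the blow-up of $\mathbb C^n$ along $\{z_1=z_2=0\}$, and $E$
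is the exceptional divisor.

The vector field $\xi $ vanishes on $\pi ^{-1}(o)$, so $w(z_1)=w(z_2)$. By Lemma
5 this common weight is $\sqrt 2$. Computing $\Delta f$ on $\pi ^{-1}(o)$ in the
coordinates $(z_2/z_1,z_1,z_3,\dots ,z_n)$, we find
\begin{equation*}
2-\sqrt 2=R=n-\sqrt 2-\sum_{a\geq 3}w(z_a).
\end{equation*}
By (\ref{lich}), the functions $z_3,\dots ,z_n$ have weight $1$ and parallel
differentials. Therefore $M$ splits, holomorphically and isometrically, as
$M'\times \mathbb C^{n-2}$, where $M'=\{z_3=\dots =z_n=0\}$. The factor $M'$ is a
shrinker on the blow-up of $\mathbb C^2$, so it is $M_{FIK}$. $\blacksquare $

\textit{Proof of Corollary 1.}

In view of Theorem 1, we only have to check that $\max R=2-\sqrt 2$ on
$M_{FIK}$. This soliton is $U(2)$-invariant, and $\xi $ is $\sqrt 2$ times the
Euler vector field \cite{FIK}. So $f=2-\sqrt 2+\sqrt 2x$, where $x\geq 0$ is the
moment map of the Hopf action. The push-forward of the volume measure under $x$
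is a multiple of $(1+x)dx$. Integrating $\Delta _ff=2-f$ against $e^{-f}dv$ over
a superlevel set of $f$, we get
\begin{equation*}
|\nabla f|^2=\frac{2e^{\sqrt 2x}}{1+x}\int_x^\infty (y^2-1)e^{-\sqrt 2y}dy
=\frac{\sqrt 2x^2+2x}{1+x}.
\end{equation*}
Consequently
\begin{equation*}
R=f-|\nabla f|^2=\frac{2-\sqrt 2}{1+x},
\end{equation*}
and the maximum $2-\sqrt 2$ is attained on the exceptional curve.
$\blacksquare $

\textit{Proof of Corollary 2.}

Let $\ell $ be the lower limit in the statement, and choose times
$t_i\rightarrow T$ which realize it. We apply the theorem of Enders, M\"uller and
Topping \cite{EMT} at a singular point. A subsequence of the rescaled metrics
$(T-t_i)^{-1}g(t_i)$ converges smoothly to a complete nonflat shrinker,
normalized as in (\ref{soliton}). The limit is K\"ahler and has $R\leq \ell $. By
Corollary 1 we have $\ell \geq 2-\sqrt 2$, and in the case of equality the limit
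is $M_{FIK}\times \mathbb C^{n-2}$. $\blacksquare $

\end{document}
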